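\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\comp}{\mathfrak{c}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Coercivity of effective actions on three-manifolds,\\ and proof of the properness of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the effective action, or height, $h=-\log\det(\Delta+\beta R)$ on closed three-manifolds, with no restriction on the topology or the conformal class. If the volume is one and the operator is non-negative, we prove that the harmonic radius $\rho$ satisfies
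\[
\int_M\rho^{-3}\le C\Big(h+K\Big(1+\int_M|\Ric|^2\Big)^{3/4}\Big),
\]
where $C$ and $K$ depend only on $\beta$. Hence the height is proper once the $L^2$ norm of the curvature is bounded, which is a three-dimensional counterpart of the theorem of Osgood, Phillips and Sarnak.

For the ordinary Laplacian, the infimum of the right-hand side over all metrics equals, up to universal factors, the least volume of a metric of bounded geometry on $M$. Moreover, every closed three-manifold carries a $W^{2,2}$ metric minimizing $h+\alpha\int|\Ric|^2$, for each $\alpha>0$.

The proofs rest on an inequality for the heat kernel which holds on every closed manifold and at all times, with constants independent of the dimension:
\[
\int_M\log\big((4\pi t)^{n/2}p_t(x,x)\big)\,dx\ge\frac t6\int_MR-\frac{t^2}{120}\int_M|\Ric|^2 .
\]
\end{abstract}

\section{Introduction}
\label{sec:intro}
Zeta determinants became a tool of Riemannian geometry when Osgood, Phillips and Sarnak showed that, on a closed surface, the height $-\log\det\Delta$ singles out the metrics of constant curvature and prevents degeneration (\cite{OPS1}, \cite{OPS2}). In higher dimensions the determinant has mostly been accessible in three situations. The spectrum may be explicit, as for the operators $\Delta+\beta R$ on round spheres, whose determinants M\o ller followed into high dimensions \cite{Mo}. The metric may vary in one conformal class, where Polyakov formulas apply \cite{BCY}. Or it may stay close to a critical metric (\cite{Ri}, \cite{Ok}). Our aim is to control the determinant on the space of all closed three-manifolds.

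The closest earlier results concern isospectral sets. In dimension three these were shown to be compact within a conformal class by Chang and Yang \cite{CY}, and under a non-collapsing hypothesis by Anderson \cite{An1} and Brooks, Perry and Petersen \cite{BPP}. Li, Wu and Zhou \cite{LWZ} recently removed that hypothesis, by bounding the shortest closed geodesic in terms of the spectrum. Those theorems keep the whole spectrum fixed. Here the spectrum is allowed to vary, as it must in an extremal problem, and collapse is measured by the determinant itself.

In Section \ref{sec:heat} we bound the heat kernel from below on the diagonal, in any dimension. The key point is to compare the Brownian bridge with a time-changed heat flow, whose cost is a Fisher information. Once the base point is averaged over the manifold, the Ricci term in Bochner's formula becomes the total scalar curvature plus a term which can be completed to a square. Lower bounds by a trial drift go back to stochastic control theory \cite{Fl}, the evolution of the Fisher information underlies Ni's entropy formula \cite{Ni}, and the Fisher metric of the heat kernel has lately been applied to volume growth by Ge \cite{Ge}. We have not found the resulting inequality in the literature.

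In Section \ref{sec:det} we turn to determinants in dimension three. Because Theorem \ref{thm:heat} involves a logarithm, the remainder in the heat trace expansion dominates the integral of a non-negative density, up to a curvature error. Each collapsed ball contributes a definite amount to this integral, whatever its radius. Counting balls gives the main result, Theorem \ref{thm:main}, and with it the properness of the height.

In Section \ref{sec:extremal} we vary the metric. We show that the least value of the effective action measures the complexity of the manifold, and that minimizers exist. Two questions are not settled here. We do not know whether the curvature term can be dropped from our upper bound for the determinant, so we do not decide whether the round $S^3$ is a global maximum of $\det\Delta$. And we obtain the minimizers in $W^{2,2}$ only, without proving that they are smooth.

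\section{Heat kernels in arbitrary dimension}
\label{sec:heat}
All manifolds are closed and connected, and metrics are smooth unless we say otherwise. We write $\Delta=-\mathrm{div}\,\nabla$, $R$ for the scalar curvature, and $p_t(x,y)$ for the kernel of $e^{-t\Delta}$.

\begin{definition}
Let $V\in C^\infty(M^n)$ be real, let $L=\Delta+V$, and let $k_t(x,y)>0$ be the kernel of $e^{-tL}$. We put
\[
q_t(x):=(4\pi t)^{n/2}k_t(x,x),\qquad a:=\int_M\Big(\frac R6-V\Big),\qquad E:=\int_M|\Ric|^2 .
\]
\end{definition}

\begin{theorem}\label{thm:heat}
For every closed Riemannian manifold and every $t>0$,
\begin{equation}\label{eq:log}
\int_M\log q_t\ge at-\frac{Et^2}{120}.
\end{equation}
Equivalently,
\begin{equation}\label{eq:trace}
(4\pi t)^{n/2}\Tr e^{-tL}-\vol(M)-at\ \ge\ \int_M\big(q_t-1-\log q_t\big)-\frac{Et^2}{120},
\end{equation}
where the integrand on the right is non-negative.
\end{theorem}

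\begin{remark}
For $V=0$ the heat expansion \cite{Gi} gives
\[
\int_M\log q_t=at+\frac{t^2}{180}\int_M\big(|\Rm|^2-|\Ric|^2\big)+O(t^3).
\]
So \eqref{eq:log} is exact to first order. On the round $S^n$ we have $|\Rm|^2/|\Ric|^2=2/(n-1)$, and letting $n\to\infty$ shows that $1/120$ cannot be replaced by a dimension-free constant smaller than $1/180$.
\end{remark}

\begin{proof}
Write $W=\vol(M)$. All spatial derivatives below are taken in $y$, and $\iint$ denotes integration over $(x,y)\in M\times M$.

We first bound the total Fisher information. Put
\[
f=\log p_t(x,y),\qquad I(t)=\iint p_t|\nabla f|^2,\qquad A=\nabla^2f+\frac g{2t}.
\]
Bochner's formula gives the standard identity
\begin{equation}\label{eq:bochner}
I'(t)=-2\iint p_t\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big).
\end{equation}
Integration by parts gives $\iint p_t\tr\nabla^2f=-I$, and therefore
\begin{equation}\label{eq:hess}
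\iint p_t|\nabla^2f|^2=\iint p_t|A|^2+\frac It-\frac{nW}{4t^2}.
\end{equation}
For the Ricci term we differentiate $\int_Mp_t(x,y)\,dx=1$ twice in $y$. This yields
\[
\int_Mp_t\,\big(\nabla^2f+\nabla f\otimes\nabla f\big)\,dx=0\qquad\text{for every }y.
\]
Contracting with $\Ric$ at $y$ and integrating in $y$, we obtain
\begin{equation}\label{eq:ric}
\iint p_t\,\Ric(\nabla f,\nabla f)=\frac1{2t}\int_MR-\iint p_t\langle\Ric,A\rangle .
\end{equation}
By \eqref{eq:bochner}, \eqref{eq:hess} and \eqref{eq:ric},
\[
\frac d{dt}\Big(\frac{nWt}2-t^2I\Big)=t\int_MR+2t^2\iint p_t\big(|A|^2-\langle\Ric,A\rangle\big)\ge t\int_MR-\frac{t^2E}2,
\]
where we used $|A|^2-\langle\Ric,A\rangle\ge-\frac14|\Ric|^2$ and $\int_Mp_t\,dx=1$. On our fixed manifold the Li--Yau inequality \cite{LY} reads $|\nabla f|^2-2\partial_tf\le C_g/t$ for $t\le1$. Integrating it against $p_t$ shows that $t^2I(t)\to0$ as $t\to0$. Hence
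\begin{equation}\label{eq:fisher}
I(t)\le\frac{nW}{2t}-\frac12\int_MR+\frac{tE}6\qquad\text{for all }t>0.
\end{equation}

Now fix $t$, and for $0<s<t$ define
\[
\tau(s)=\frac{s(t-s)}t,\qquad \ell=\log k_{t-s}(x,y),\qquad\Phi(s)=\iint p_{\tau(s)}\,\ell .
\]
Then $\Phi(0+)=\int_M\log k_t(x,x)\,dx$. We have $\partial_s\ell=\Delta\ell-|\nabla\ell|^2+V$ and $\partial_sp_{\tau(s)}=-\tau'\Delta p_\tau$, with $1-\tau'=2s/t$. Integrating by parts and completing the square,
\begin{equation}\label{eq:phi}
\Phi'(s)=\iint\Big(\frac{2s}t\langle\nabla p_\tau,\nabla\ell\rangle-p_\tau|\nabla\ell|^2\Big)+\int_MV\le\frac{s^2}{t^2}\,I(\tau(s))+\int_MV .
\end{equation}

It remains to examine the endpoint $s=t-\delta$ as $\delta\to0$. Let $d=d(x,y)$. The Cheeger--Yau comparison theorem (\cite{ChY}, see \cite{LX} for an explicit form), together with $k_\delta\ge e^{-\delta\max V}p_\delta$, gives
\[
\log k_\delta(x,y)\ge-\frac n2\log(4\pi\delta)-\frac{d^2}{4\delta}-C_{g,V}\,(d^2+\delta).
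\]
Laplacian comparison gives $-\Delta d^2\le2n+C_gd^2$ weakly. Thus $\int_Mp_\tau d^2\,dy\le2n\tau+O(\tau^2)$, uniformly in $x$. Since $\tau(t-\delta)\le\delta$, it follows that
\begin{equation}\label{eq:end}
\Phi(t-\delta)\ge-\frac{nW}2\big(\log(4\pi\delta)+1\big)-O(\delta).
\end{equation}
We integrate \eqref{eq:phi} over $(0,t-\delta)$ and insert \eqref{eq:fisher} and \eqref{eq:end}. The integrals which occur are
\[
\int_0^{t-\delta}\frac{s^2}{t^2\,\tau(s)}\,ds=\log\frac t\delta-1+\frac\delta t,\qquad\int_0^t\frac{s^2}{t^2}\,ds=\frac t3,\qquad\int_0^t\frac{s^2}{t^2}\,\tau(s)\,ds=\frac{t^2}{20}.
\]
The terms in $\log\delta$ cancel, and in the limit $\delta\to0$ we get
\[
\Phi(0+)\ge-\frac{nW}2\log(4\pi t)+\frac t6\int_MR-\frac{t^2E}{120}-t\int_MV .
\]
This is \eqref{eq:log}. Since $\int_Mq_t=(4\pi t)^{n/2}\Tr e^{-tL}$, it is equivalent to \eqref{eq:trace}.
\end{proof}

\section{Laplace operator determinants in dimension three}
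\label{sec:det}
From now on $n=3$ and
\[
L=\Delta+\beta R,\qquad\beta\in\RM .
\]
We assume that $L\ge0$, so that $\kappa:=\dim\ker L\le1$. This is automatic for the ordinary Laplacian, $\beta=0$. For the Yamabe operator, $\beta=1/8$, it says that the conformal class is of non-negative type. The height is
\[
h:=\zeta_L'(0)=-\log\det L,
\]
with the kernel omitted from $\zeta_L$. The letters $c$ and $C$ denote positive constants which depend only on $\beta$, unless indicated otherwise.

\begin{definition}
The harmonic radius $\rho(x)$ is the supremum of the $r$ for which $B(x,r)$ carries a harmonic coordinate chart in which
\[
\tfrac12\delta_{ij}\le g_{ij}\le2\delta_{ij}\ \text{ as forms},\qquad r\int_{B(x,r)}\big(|\partial^2g|^2+|\partial g|^4\big)\le1 .
\]
We put
\[
N(g):=\int_M\rho^{-3}.
\]
\end{definition}
Restricting charts to smaller balls shows that $\rho$ is $1$-Lipschitz, and clearly
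\begin{equation}\label{eq:chartvol}
cs^3\le\vol B(x,s)\le Cs^3\qquad\text{for }s\le\rho(x).
\end{equation}
The number $N(g)$ is scale invariant. It is comparable to the number of such charts needed to cover $M$.

\begin{theorem}\label{thm:main}
There are constants $C$ and $K$, depending only on $\beta$, such that
\begin{equation}\label{eq:main}
N(g)\le C\big(h+K(1+E)^{3/4}\big)
\end{equation}
for every closed Riemannian three-manifold of unit volume on which $L\ge0$. In particular
\[
\det L\le\exp\big(K(1+E)^{3/4}-N(g)/C\big).
\]
\end{theorem}

\begin{remark}
The dependence on $h$ is of the right order. On the flat torus with sides $\ell$, $\ell^{-1/2}$, $\ell^{-1/2}$, Poisson summation gives $h\sim\zeta_R(3)/(\pi\ell^3)$ as $\ell\to0$, where $\zeta_R$ is the Riemann zeta function. Here $E=0$ and $N$ is comparable to $\ell^{-3}$.
\end{remark}

We need two geometric lemmas. The first is the Petersen--Wei volume comparison \cite{PW}, stated for neighbourhoods $B(Z,s)$ of finite sets. We prove this version in Section \ref{sec:proof}.

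\begin{lemma}\label{lem:vol}
Let $Z\subset M^3$ be finite and non-empty, and let $0<r<r'$. Then
\[
\Big(\frac{\vol B(Z,r')}{r'^3}\Big)^{1/4}\le\Big(\frac{\vol B(Z,r)}{r^3}\Big)^{1/4}+\Big(36\,r'\int_{B(Z,r')}|\Ric|^2\Big)^{1/4}.
\]
In particular, letting $r\to0$,
\begin{equation}\label{eq:tube}
\vol B(Z,r')\le C\Big(r'^3\,\#Z+r'^4\int_{B(Z,r')}|\Ric|^2\Big).
\end{equation}
\end{lemma}

The second collects known regularity results. Parts (i) and (ii) are the convergence theory for integral curvature bounds (\cite{Ya}, \cite[\S3]{An2}, \cite{Pe}), where one uses that $|\Rm|\le2|\Ric|$ in dimension three. Part (iii) is the smoothing theorem of \cite{PWY}, combined with the injectivity radius estimate of \cite{CGT}.

\begin{lemma}\label{lem:reg}
The following hold for closed three-manifolds.
\begin{itemize}
\item[(i)] For each $w>0$ there is $c(w)>0$ with this property. If $r\int_{B(y,r)}|\Ric|^2\le1$, and $\vol B(z,s)\ge ws^3$ for all $z\in B(y,r)$ and $s\le r$, then $\rho(y)\ge c(w)\,r$.
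\item[(ii)] A sequence of manifolds with unit volume and $\rho\ge\rho_0>0$ has a subsequence whose members are diffeomorphic to one manifold. After pulling back by suitable diffeomorphisms, their metrics converge uniformly, and weakly in $W^{2,2}$, to a positive definite $W^{2,2}$ metric.
\item[(iii)] If $\rho\ge\rho_0>0$ on $(M,g)$ and $m\ge0$, there is a metric $g'$ with $\frac12g\le g'\le2g$, with $|\nabla^j\Rm_{g'}|\le C(m,\rho_0)$ for $j\le m$, and with $\inj(g')\ge1/C(m,\rho_0)$.
\end{itemize}
\end{lemma}

Define the remainder of the heat trace by
\[
\Theta(t):=\Tr e^{-tL}-(4\pi t)^{-3/2}\big(\vol(M)+at\big).
\]
It is $O(t^{1/2})$ as $t\to0$, and Theorem \ref{thm:heat} shows that
\begin{equation}\label{eq:theta}
\Theta(t)+Et^{1/2}\ge(4\pi t)^{-3/2}\int_M\big(q_t-1-\log q_t\big)\ge0 .
\end{equation}
Split the Mellin transform $\Gamma(s)\zeta_L(s)=\int_0^\infty t^{s-1}(\Tr e^{-tL}-\kappa)\,dt$ at any $T>0$, and use $1/\Gamma(s)=s+\gamma s^2+\dots$, where $\gamma$ is Euler's constant. This gives
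\begin{equation}\label{eq:height}
\begin{split}
h={}&\int_0^T\Theta(t)\,\frac{dt}t+\int_T^\infty\big(\Tr e^{-tL}-\kappa\big)\frac{dt}t\\
&-(4\pi)^{-3/2}\Big(\frac23\vol(M)\,T^{-3/2}+2aT^{-1/2}\Big)-\kappa(\gamma+\log T).
\end{split}
\end{equation}
In the next two propositions $\vol(M)=1$ and $T:=(1+E)^{-1/2}$.

\begin{proposition}\label{prop:height}
We have
\[
\int_0^T\big(\Theta(t)+Et^{1/2}\big)\frac{dt}t\le h+C(1+E)^{3/4}.
\]
\end{proposition}

\begin{proof}
In \eqref{eq:height} the second integral is non-negative, and so is $-\kappa\log T$. By Cauchy--Schwarz, $|a|\le CE^{1/2}$. Hence each of $T^{-3/2}$, $|a|T^{-1/2}$, $\kappa\gamma$ and $\int_0^TEt^{-1/2}dt=2ET^{1/2}$ is at most $C(1+E)^{3/4}$.
\end{proof}

The following proposition is the heart of the proof. We fix the constant $v:=e^{-33}$.

\begin{proposition}\label{prop:count}
Let $0<t_0<T$ be such that $\vol B(x,s)>vs^3$ for all $x\in M$ and all $s\le\sqrt{2t_0}$. Then
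\[
N(g)\le C(1+E)^{3/4}+C\int_{t_0}^T\big(\Theta(t)+Et^{1/2}\big)\frac{dt}t .
\]
\end{proposition}

\begin{proof}
Put $r_0=\sqrt T$, and fix $\varepsilon\in(0,1)$ so small that
\begin{equation}\label{eq:eps}
252\,\varepsilon\le\frac v{16\cdot343},\qquad|\beta|\sqrt{3\varepsilon v}\le\frac v{32}.
\end{equation}
For $x\in M$ let $r(x)$ be the largest $r\le r_0$ such that
\begin{equation}\label{eq:rx}
\vol B(x,s)\ge vs^3\quad\text{for all }s\le r,\qquad r\int_{B(x,20r)}|\Ric|^2\le\varepsilon .
\end{equation}
This function has a positive lower bound on $M$. By continuity in $r$, at least one of the following holds for $r=r(x)$:
\[
\text{(a)}\ \ r=r_0,\qquad\text{(b)}\ \ r\int_{B(x,20r)}|\Ric|^2=\varepsilon,\qquad\text{(c)}\ \ \vol B(x,r)=vr^3 .
\]

We first check that the geometry near $x$ is controlled at the scale $r=r(x)$. If $z\in B(x,6r)$, then $B(x,r)\subset B(z,7r)\subset B(x,20r)$. Lemma \ref{lem:vol} with $Z=\{z\}$ and $r'=7r$, together with \eqref{eq:eps} and \eqref{eq:rx}, gives
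\[
\vol B(z,s)\ge\frac v{16\cdot343}\,s^3\qquad\text{for }s\le r .
\]
By Lemma \ref{lem:reg}(i), $\rho\ge cr$ on $B(x,5r)$. By \eqref{eq:tube}, $\vol B(x,5r)\le Cr^3$. Hence
\[
\int_{B(x,5r(x))}\rho^{-3}\le C .
\]
By Vitali's covering lemma there are disjoint balls $B_i=B(x_i,r_i)$, with $r_i=r(x_i)$, whose fivefold enlargements cover $M$. So $N(g)$ is at most $C$ times the number of these balls. We count the three types in turn.

Balls of type (a) have volume at least $vr_0^3$. There are at most $v^{-1}r_0^{-3}=v^{-1}(1+E)^{3/4}$ of them.

For type (b), let $s=2^{-j}r_0$ with $j\ge0$, and consider the balls with $s/2<r_i\le s$. Their centres satisfy $\int_{B(x_i,20s)}|\Ric|^2\ge\varepsilon/s$. Choose a maximal set $Z$ of these centres for which the balls $B(z,20s)$ are disjoint. Then $\#Z\le sE/\varepsilon$, and all the $B_i$ in question lie in $B(Z,41s)$. By \eqref{eq:tube} this set has volume at most $Cs^4E$. Each $B_i$ has volume at least $v(s/2)^3$, so there are at most $CsE$ of them. Summing over $j$, the number of balls of type (b) is at most $Cr_0E\le C(1+E)^{3/4}$.

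Finally let $B=B(x,r)$ be of type (c), and put $\varphi=(r-d(x,\cdot))_+$. By \eqref{eq:rx} at $s=r/2$, and by \eqref{eq:eps},
\[
\int\varphi^2\ge\frac{vr^5}{32},\qquad\int|\nabla\varphi|^2=vr^3,\qquad\int|\beta R|\varphi^2\le|\beta|\,r^2\Big(\frac{3\varepsilon}r\Big)^{1/2}(vr^3)^{1/2}\le\frac{vr^3}{32}.
\]
So the Rayleigh quotient of $\varphi$ for $L$ is at most $33/r^2$. As $\varphi$ vanishes outside $B$, Jensen's inequality for its spectral measure gives, for $t\le r^2$,
\[
\int_Bk_t(y,y)\,dy=\Tr\big(1_Be^{-tL}1_B\big)\ge\frac{\langle\varphi,e^{-tL}\varphi\rangle}{\|\varphi\|_2^2}\ge e^{-33}=v .
\]
Now $q-1-\log q\ge q/2-\log2$ for all $q>0$. Therefore, for $r^2/2\le t\le r^2$,
\[
(4\pi t)^{-3/2}\int_B\big(q_t-1-\log q_t\big)\ge\frac v2-(2\pi)^{-3/2}\,v\log2\ge\frac v4 .
\]
The sets $B_i\times[r_i^2/2,r_i^2]$ of type (c) are disjoint. They lie in $M\times[t_0,T]$, by the choice of $t_0$. Since $q_t-1-\log q_t\ge0$ everywhere, \eqref{eq:theta} shows that each of them contributes at least $\frac v4\log2$ to
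\[
\int_{t_0}^T\big(\Theta(t)+Et^{1/2}\big)\frac{dt}t .
\]
This bounds the number of balls of type (c) and finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis of Proposition \ref{prop:count} holds for all small $t_0$. The integrand there is non-negative by \eqref{eq:theta}, so the integral may be extended down to $0$. Proposition \ref{prop:height} then gives \eqref{eq:main}.
\end{proof}

\begin{corollary}[Properness of the height]\label{cor:proper}
On every closed three-manifold of unit volume with $L\ge0$,
\[
\min_M\rho\ge e^{-CN(g)}\ge\exp\Big(-C\big(h+K(1+E)^{3/4}\big)\Big).
\]
Hence, for each $\Lambda$, those with $E\le\Lambda$ and $\det L\ge1/\Lambda$ have finitely many diffeomorphism types, and they form a precompact set in the sense of Lemma \ref{lem:reg}(ii).
\end{corollary}

\begin{proof}
Let $\rho_*=\max\rho$. Since the volume is one, $N\ge\rho_*^{-3}$, while $\rho_*\le C$ by \eqref{eq:chartvol}. So $N\ge c$ and $\rho_*\ge N^{-1/3}\ge e^{-N}$. For each $j\ge0$ with $8^{-j}\rho_*\ge\min\rho$ there is, by connectedness, a point $y_j$ with $\rho(y_j)=8^{-j}\rho_*$. On $B(y_j,\rho(y_j)/2)$ the function $\rho$ lies between $\frac12\rho(y_j)$ and $\frac32\rho(y_j)$. These balls are therefore disjoint, and each contributes at least $c$ to $N$. So there are at most $CN$ such $j$, and $\min\rho\ge8^{-CN}\rho_*\ge e^{-C'N}$. Now apply Theorem \ref{thm:main} and Lemma \ref{lem:reg}(ii).
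\end{proof}

\begin{remark}
In dimension three the next heat invariant of $L$ is \cite{Gi}
\[
a_2=\int_M\Big(\frac12\Big(\frac16-\beta\Big)^2R^2+\frac1{60}\Big|\Ric-\frac R3g\Big|^2\Big),
\]
so $E\le Ca_2$ whenever $\beta\ne1/6$. Thus three spectral invariants, namely the volume, $a_2$ and the determinant, already leave only finitely many possibilities for the manifold. For $\beta=0$ and a fixed spectrum, finiteness is due to \cite{LWZ}.
\end{remark}

\section{Extremal determinants on rescaled manifolds}
\label{sec:extremal}
In this section $L=\Delta$, so all constants are universal, and $K$ is the constant of Theorem \ref{thm:main}. We compare the effective action with the following measure of the complexity of a closed three-manifold:
\[
\comp(M):=\inf\big\{\vol(M,g):\ |\mathrm{sec}_g|\le1,\ \inj(g)\ge1\big\}.
\]

\begin{theorem}\label{thm:comp}
For every closed three-manifold $M$,
\[
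C^{-1}\comp(M)\le\inf_{\vol(g)=1}\Big(h(g)+K\big(1+E(g)\big)^{3/4}\Big)\le C\,\comp(M).
\]
\end{theorem}

\begin{remark}
A manifold of bounded geometry has a triangulation with a number of simplices proportional to its volume (see \cite{BDG}). So the Heegaard genus, the Betti numbers, the simplicial volume and $\log|\mathrm{Tor}\,H_1(M)|$ are all at most $C(h+K(1+E)^{3/4})$, for every metric of unit volume.
\end{remark}

\begin{proof}
For the left inequality it suffices, by Theorem \ref{thm:main}, to show that $\comp(M)\le CN(g)$ for every $g$. Choose a maximal family of disjoint balls $B(x_i,\rho_i/100)$, where $\rho_i=\rho(x_i)$. As $\rho$ is $1$-Lipschitz, the balls $B(x_i,3\rho_i/100)$ cover $M$. Let $\chi_i\ge0$ be a standard bump function at scale $\rho_i$ in the harmonic chart about $x_i$, equal to $1$ on $B(x_i,3\rho_i/100)$ and supported in $B(x_i,\rho_i/10)$.

By \eqref{eq:chartvol}, the ball $B_x=B(x,\rho(x)/10)$ meets at most $C$ of these supports, and the corresponding $\rho_i$ are comparable to $\rho(x)$. The chart bounds then show that $\sigma=\sum_i\rho_i\chi_i$ satisfies
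\[
c\rho\le\sigma\le C\rho,\qquad|\nabla\sigma|\le C,\qquad\int_{B_x}|\nabla^2\sigma|^2\le C\rho(x).
\]
They also give $\int_{B_x}|\Ric|^2\le C/\rho(x)$. The metric $\hat g=\sigma^{-2}g$ has volume at most $CN(g)$, and the conformal transformation law for the Ricci tensor gives
\[
\int_{B_x}|\Ric_{\hat g}|_{\hat g}^2\,d\vol_{\hat g}\le C\int_{B_x}\sigma\big(|\Ric|^2+\sigma^{-2}|\nabla^2\sigma|^2+\sigma^{-4}|\nabla\sigma|^4\big)\le C .
\]
On $B_x$ the metric $\hat g$ is uniformly equivalent to $\rho(x)^{-2}$ times the Euclidean metric of the chart. Hence $B_x$ contains the $\hat g$-ball of radius $c$ about $x$, and all $\hat g$-balls of radius $s\le c$ have volume at least $cs^3$. By Lemma \ref{lem:reg}(i), the harmonic radius of $\hat g$ is at least $c$. Lemma \ref{lem:reg}(iii) and a rescaling by a universal factor now produce a metric with $|\mathrm{sec}|\le1$, $\inj\ge1$ and volume at most $CN(g)$.

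For the right inequality, start from a metric with $|\mathrm{sec}|\le1$, $\inj\ge1$ and volume at most $2\comp(M)$. Lemma \ref{lem:reg}(i) and (iii) give a metric $g'$ of volume $W$, with $c\le W\le C\comp(M)$, with $\inj\ge c$, and with universal bounds on any fixed number of derivatives of the curvature. The heat parametrix is then uniform, so for $g'$ we have $|a|\le CW$ and $|\Theta(t)|\le CWt^{1/2}$ for $t\le1$. Let $\lambda_1\le\lambda_2\le\dots$ be the positive eigenvalues of $g'$. Using \eqref{eq:height} with $T=1$, and $\int_1^\infty e^{-t\lambda}\,dt/t\le e^{-\lambda}\log(1+1/\lambda)$, we find
\begin{equation}\label{eq:upper}
h(g')\le CW+\sum_{j\ge1}e^{-\lambda_j}\log\Big(1+\frac1{\lambda_j}\Big).
\end{equation}

To handle the small eigenvalues, discretize $(M,g')$ at a small universal scale. This gives a connected graph of bounded degree with $m$ vertices, where $2\le m\le CW$. If $0=\mu_0<\mu_1\le\dots\le\mu_{m-1}\le C$ are the eigenvalues of its Laplacian, then $\lambda_j\ge c\mu_j$ for $j<m$, by Mantuano's theorem \cite{Ma}. Kirchhoff's matrix-tree theorem gives $\mu_1\cdots\mu_{m-1}\ge1$. Therefore
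\[
\sum_{j=1}^{m-1}\log\Big(1+\frac1{\lambda_j}\Big)\le\sum_{j=1}^{m-1}\log\frac{1+c\mu_j}{c\mu_j}\le Cm\le CW .
\]
For $j\ge m$ we have $\lambda_j\ge c\mu_{m-1}\ge c$, so these terms of \eqref{eq:upper} sum to at most $C\Tr e^{-\Delta}\le CW$. Hence $h(g')\le CW$.

Finally put $g=W^{-2/3}g'$, which has unit volume. Since $\zeta_\Delta(0)=-1$,
\[
h(g)=h(g')+\tfrac23\log W\le CW,\qquad E(g)=W^{1/3}E(g')\le CW^{4/3},
\]
and the right inequality follows.
\end{proof}

We now look for minimizers. Let $\mathcal M(M)$ be the set of positive definite metrics of class $W^{2,2}$ and unit volume on $M$. Such metrics are continuous and have curvature in $L^2$. Their Laplacians, defined by the Dirichlet form, have discrete spectrum. So $E$, $a$ and $\Theta$ make sense, and we define $h$ by \eqref{eq:height}. The proof below shows that this gives a value in $(-\infty,+\infty]$.

\begin{theorem}\label{thm:min}
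For every closed three-manifold $M$ and every $\alpha>0$, the effective action
\[
\mathcal A_\alpha(g)=h(g)+\alpha\int_M|\Ric_g|^2
\]
attains a finite minimum on $\mathcal M(M)$. For each $\Lambda$, this minimum is below $\Lambda$ for only finitely many $M$, up to diffeomorphism.
\end{theorem}

\begin{remark}
The determinant is essential. Minimizing sequences for $E$ alone may collapse \cite{An2}, and on a non-abelian nilmanifold the infimum of $E$ is zero and is not attained.
\end{remark}

\begin{proof}
We first extend our estimates to $g\in\mathcal M(M)$. Take smooth metrics $g_i$ of unit volume converging to $g$ in $W^{2,2}$, and hence uniformly. Then $E(g_i)\to E(g)$ and $a(g_i)\to a(g)$. By the min-max principle, $\lambda_j(g_i)/\lambda_j(g)\to1$ uniformly in $j$, so $\Theta_{g_i}\to\Theta_g$ locally uniformly on $(0,\infty)$. Thus $\Theta+Et^{1/2}\ge0$ holds for $g$. It follows that \eqref{eq:height} defines a number in $(-\infty,+\infty]$, independent of $T$, and that the proof of Proposition \ref{prop:height} applies to $g$.

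Since $g$ is continuous, one $t_0$ satisfies the hypothesis of Proposition \ref{prop:count} for all large $i$. Passing to the limit there, and then using Proposition \ref{prop:height} for $g$, we obtain
\begin{equation}\label{eq:rough}
0\le\limsup_{i\to\infty}N(g_i)\le C\big(h(g)+K(1+E(g))^{3/4}\big).
\end{equation}
In particular $\mathcal A_\alpha\ge\alpha E-K(1+E)^{3/4}$. So $\mathcal A_\alpha$ is bounded below, and $\mathcal A_\alpha(g)\le\Lambda$ bounds $E(g)$ and $h(g)$ in terms of $\alpha$ and $\Lambda$. By \eqref{eq:rough} and Corollary \ref{cor:proper}, the $g_i$ then have $\rho\ge\rho_0(\alpha,\Lambda)$ for large $i$. Lemma \ref{lem:reg}(ii) gives the finiteness statement.

Let $g^1,g^2,\ldots\in\mathcal M(M)$ be a minimizing sequence. The infimum is finite, as smooth metrics have finite action. By the above we may choose smooth metrics $\tilde g^m$ of unit volume, with harmonic radius at least some $\rho_0>0$, such that
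\[
e^{-1/m}g^m\le\tilde g^m\le e^{1/m}g^m,\qquad|E(g^m)-E(\tilde g^m)|+|a(g^m)-a(\tilde g^m)|\le1/m .
\]
By Lemma \ref{lem:reg}(ii), after passing to a subsequence and pulling back, $\tilde g^m$ converges uniformly and weakly in $W^{2,2}$ to some $g^\infty\in\mathcal M(M)$. First derivatives converge in $L^4$ by Rellich's theorem, so the Ricci tensors converge weakly in $L^2$. Hence
\[
a(g^m)\to a(g^\infty),\qquad E(g^\infty)\le\liminf E(g^m).
\]
By the min-max principle, the heat traces of $g^m$ converge to that of $g^\infty$ for each $t>0$.

Now use \eqref{eq:height} with $T=1$. The integrands $\Theta_{g^m}(t)/t$ on $(0,1)$ are bounded below by the integrable function $-t^{-1/2}\sup_mE(g^m)$, and the integrands on $(1,\infty)$ are non-negative. Fatou's lemma gives $h(g^\infty)\le\liminf h(g^m)$. Therefore $\mathcal A_\alpha(g^\infty)\le\liminf\mathcal A_\alpha(g^m)$, and $g^\infty$ is a minimizer.
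\end{proof}

\section{Proof of a volume lemma}
\label{sec:proof}
\begin{proof}[Proof of Lemma \ref{lem:vol}]
We follow the argument of \cite{PW}. For $z\in Z$ and a unit vector $\xi\in T_zM$, let $b=b(z,\xi)$ be the largest $s$ with $d(Z,\exp_z(s\xi))=s$. The points $\exp_z(s\xi)$ with $0<s<b$ parametrize $M$ up to a null set. Let $\theta(s)$ be the volume density in these polar coordinates, extended by zero for $s\ge b$.

On $(0,b)$ the mean curvature $H=\theta'/\theta$ satisfies $H'+H^2/2\le|\Ric|$. Put $\psi=(H-2/s)_+$, which is $O(s)$ as $s\to0$. Where $\psi>0$ we have
\[
\psi'+\frac{\psi^2}2+\frac{2\psi}s\le|\Ric| ,
\]
and hence, on all of $(0,b)$,
\[
(\psi^3\theta)'\le\Big(3|\Ric|\psi^2-\frac{\psi^4}2\Big)\theta\le\Big(9|\Ric|^2-\frac{\psi^4}4\Big)\theta .
\]
Integrating along each ray, and then over $(z,\xi)$, gives
\begin{equation}\label{eq:psi}
\int_{B(Z,r')}\psi^4\le e:=36\int_{B(Z,r')}|\Ric|^2 .
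\end{equation}

Next, $(s\theta)'-3\theta=s(H-2/s)\theta\le s\psi\theta$ on $(0,b)$. So for every $s>0$,
\[
s\theta(s)-3\int_0^s\theta\le s\int_0^{\min(s,b)}\psi\theta ,
\]
the left side being non-positive when $s\ge b$. The function $U(s)=\vol B(Z,s)$ is absolutely continuous. Integrating the last inequality over $(z,\xi)$, and using H\"older's inequality and \eqref{eq:psi}, we get
\[
sU'(s)-3U(s)\le s\,e^{1/4}\,U(s)^{3/4}\qquad\text{for almost every }s\le r'.
\]
This says that
\[
\frac d{ds}\Big(\frac{U(s)}{s^3}\Big)^{1/4}\le\frac14\,e^{1/4}s^{-3/4},
\]
and integration from $r$ to $r'$ proves the first assertion. Since $U(r)/r^3\to\frac{4\pi}3\#Z$ as $r\to0$, the bound \eqref{eq:tube} follows.
\end{proof}

\end{document}
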